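# Irreducibility of Bridgeland moduli spaces on surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Moduli spaces of semistable sheaves of large discriminant on a smooth projective surface are irreducible. We study whether this property survives Bridgeland wall-crossing. The answer is governed by an invariant $\theta(X,H)$ defined in terms of the curves on the polarized surface. If $\theta<1$, then the Bridgeland moduli stacks outside a wall of bounded radius are irreducible, normal and isomorphic in codimension one. If the surface is minimal and $\theta>1$, then wall-crossing creates components of excess dimension. For surfaces of Picard rank one we also settle the case $\theta=1$.

## 1. Introduction

Let $X$ be a smooth complex projective surface with a polarization $H$. The Hilbert schemes of points on $X$ are smooth and irreducible [Fo]. In higher rank, moduli spaces of semistable sheaves are irreducible normal local complete intersections once the discriminant $\Delta$ is large [GL, OG].

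These spaces are also moduli spaces of Bridgeland semistable objects near the large volume limit [Br, AB]. When the stability condition crosses a wall, some sheaves are destabilized and new complexes take their place. Following [ABCH], one would like to use the resulting spaces as birational models of the original one (see [Hu] for a survey). For this one has to know that they are non-empty and that no new components appear.

This is known for the projective plane [LZ], for K3 and abelian surfaces [BM, MYY], and for Enriques surfaces [NY]. The proofs use the negativity or the triviality of the canonical class $K$ to control the groups $\operatorname{Ext}^2$. On an arbitrary surface, the largest wall was studied in [BHL, CH]. To our knowledge, it has remained open whether the theorems of Fogarty, Gieseker–Li and O'Grady extend to the other chambers on a general surface.

We will show that there is an obstruction, which comes from vector bundles of high rank on curves with $K\Gamma>0$. For an effective $\mathbb R$-divisor $D=\sum k_\Gamma\Gamma$ with distinct integral curves $\Gamma$, we put
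$$\kappa(D)=\sum_\Gamma k_\Gamma^2\max(K\Gamma,0),\qquad 
\theta(X,H)=\sup_{D\ne0,\ H-D\text{ nef}}\frac{\kappa(D)}{H^2-(H-D)^2}.\tag{1.1}$$

Let us fix a rank $r\ge1$ and a first Chern class. The walls for a class $v$ with these invariants form nested semicircles in a half-plane of stability conditions. Let $\mathfrak M_\rho(v)$ be the stack of semistable objects on the semicircle of radius $\rho$. Our lower bounds on $\rho$ will be independent of $\Delta$.

We first prove that, on every surface, the slope stable sheaves destabilized by walls of radius at least $\rho$ have codimension growing linearly in $\rho$ (Theorem 5.2). In particular, $\mathfrak M_\rho(v)$ has a component birational to the moduli stack of sheaves when $\rho$ and $\Delta$ are large.

Our main result is that there are no other components if $\theta(X,H)<1$. In this case $\mathfrak M_\rho(v)$ is an irreducible, normal, locally factorial local complete intersection. It agrees with the moduli stack of sheaves outside of any prescribed codimension (Theorem 6.2). This applies to all polarizations on surfaces with nef anticanonical class, on Hirzebruch surfaces, and on Jacobian elliptic surfaces of Picard rank two over $\mathbb P^1$.

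The threshold is sharp. If $X$ is minimal and $\theta(X,H)>1$, then for every large $\Delta$ some stack $\mathfrak M_\rho(v)$, with $\rho$ of order $\sqrt\Delta$, has an additional component. Its dimension exceeds the expected one by a positive proportion (Theorem 7.2).

For Picard rank one we obtain a complete answer: irreducibility holds if and only if $X$ contains no curve of degree smaller than the degree of $K$ (Theorem 7.3). For example, consider the class of an ideal sheaf of $n$ points on a very general surface of degree $e\ge4$ in $\mathbb P^3$. The moduli stacks are irreducible for $e=4,5$. For $e\ge6$ the largest dimension of a component is asymptotic to $(e-3)n$ instead of $2n$.

We do not decide the case $\theta=1$ in higher Picard rank, nor the case $\theta>1$ on non-minimal surfaces. A lower bound on $\rho$ cannot be avoided, as the moduli spaces on $\mathbb P^2$ become empty for small $\rho$.

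Counting moduli of filtered sheaves is a classical method (see [HL, OG]). We apply it to the filtration of a semistable complex by cohomology, torsion and slope. The main new ingredient is a Bogomolov-type inequality for the factors of this filtration (Lemma 4.1). It is uniform in their ranks, which are unbounded. To control destabilized sheaves we use a vanishing theorem of Mozgovoy [Mo], which comes from the monotonicity of phases under ample twists, and a restriction theorem of Langer [La].

### Plan of the paper

In §2 we recall stability conditions and the results on semistable sheaves that we need. In §3 we estimate the dimensions of families of one-dimensional sheaves and discuss the invariant $\theta$. In §4 we estimate the dimensions of families of semistable complexes. In §5 we study the sheaves removed by wall-crossing. In §6 we prove irreducibility, and in §7 we construct components of excess dimension.

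## 2. Stability conditions and moduli stacks

### 2.1. Conventions

Let $H\in N^1_{\mathbb R}(X)$ be a positive multiple of an ample divisor, normalized by $H^2=1$. Then $H\cdot\operatorname{NS}(X)=\delta\mathbb Z$ for some $\delta>0$. We fix a very ample divisor $A\equiv\lambda H$ such that $A-K$ is ample. We use the same notation for divisors and the corresponding line bundles.

We write $x=(Hx)H+x^\perp$ for $x\in N^1_{\mathbb R}(X)$. By the Hodge index theorem, $|x^\perp|=\sqrt{-(x^\perp)^2}$ is a norm on $H^\perp$. The letter $C$ denotes positive constants that may change from line to line. Until the end of §4 they depend only on $(X,H)$, unless stated otherwise. For example,
$$|x^\perp|+|Kx|\le C\,Hx\qquad\text{for all pseudo-effective }x.\tag{2.1}$$

### 2.2. Stability conditions

Let $\beta\in N^1_{\mathbb R}(X)$ and $\rho\ge1$. For an object or a numerical class $w$ we write
$$e^{-\beta}\operatorname{ch}(w)=(r,\xi,e),\qquad d=H\xi,\qquad \mu=d/r,\qquad \nu=e-\tfrac12\rho^2r.$$
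We define
$$\langle w,w'\rangle=\xi\xi'-re'-r'e,\qquad \Delta(w)=\langle w,w\rangle,\qquad \bar\Delta(w)=\Delta(w)+|\xi^\perp|^2=d^2-\rho^2r^2-2r\nu.$$
The Riemann–Roch formula reads
$$-\chi(w,w')=\langle w,w'\rangle+\tfrac12K(r\xi'-r'\xi)-\chi(\mathcal O_X)rr'.\tag{2.2}$$
We also put $\pi(w,w')=dd'-\rho^2rr'$. If $d\ge\rho|r|$ and $d'\ge\rho|r'|$, then $(d\pm\rho r)(d'\mp\rho r')\ge0$, hence
$$\pi(w,w')\ge\rho\,|rd'-r'd|.\tag{2.3}$$
Note that $rd'-r'd\in\delta\mathbb Z$.

Let $\mathcal A\subset D^b(X)$ consist of the complexes $E$ with cohomology in degrees $-1$ and $0$ such that $H^{-1}(E)$ is torsion-free with Harder–Narasimhan (HN) slopes $\mu\le0$, and the torsion-free quotient of $H^0(E)$ has HN slopes $\mu>0$. The central charge $-\nu+i\rho d$ defines a stability condition $\sigma_{\beta,\rho H}$ with heart $\mathcal A$ [AB, MS].

We call an object *balanced* if it is semistable of phase $1/2$. This means that $0\neq E\in\mathcal A$, that $\nu(E)=0$, and that $\nu(E')\le0$ for all subobjects $E'\subset E$ in $\mathcal A$. We will need the following special case of a result of [Mo, §7.1].

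**Theorem 2.1** (Mozgovoy). *If $S,Q$ are balanced and $L$ is an ample line bundle, then $\operatorname{Hom}(S\otimes L,Q)=0$.*

### 2.3. Moduli stacks

Fix $r\ge1$, $c\in\operatorname{NS}(X)$ and $B\in N^1_{\mathbb R}(X)$, and let $\xi_0=(c-rB)^\perp$. We denote by $v$ a class of rank $r$ with $c_1=c$, integral $c_2$, and $\Delta=\Delta(v)\ge0$.

For every $\rho$ there is a unique $s\in\mathbb R$ such that $\beta=B-sH$ satisfies $\nu(v)=0$ and $d(v)>0$. It is determined by
$$d(v)^2=\Delta+|\xi_0|^2+\rho^2r^2.\tag{2.4}$$
We denote the resulting stability condition by $\sigma_\rho$, and the stack of its balanced objects of class $v$ by $\mathfrak M_\rho(v)$. Stacks of semistable objects of a fixed class are of finite type and open in the algebraic stack of complexes [Li, To, PT].

The point $\sigma_\rho$ is the top of the numerical wall of radius $\rho$ in the half-plane $\{\sigma_{B-sH,tH}\}$. These semicircles fill the region $d(v)>0$, and stability in the class $v$ is constant along each of them [Ma, MS]. A $\mu$-stable sheaf is $\sigma_\rho$-stable for $\rho\gg0$ [MS, §6].

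By a *family* we mean a constructible subset of a moduli stack. Dimensions are taken in the sense of stacks. For an irreducible family, all discrete invariants considered below are constant on a dense open subset, by generic flatness and the existence of relative HN filtrations. We refer to them as the invariants of a general member.

**Lemma 2.2.** *Consider a family of objects of $\mathcal A$, or of sheaves, that have filtrations with successive factors $W_1,\dots,W_m$. Assume that $W_i$ belongs to a family $\mathfrak W_i$ of class $w_i$, and that $\hom(W_i,W_j\otimes K)\le h_{ij}$ for $i<j$. Then the dimension of the family is at most*
$$\sum_i\dim\mathfrak W_i+\sum_{i<j}\big(h_{ij}-\chi(w_j,w_i)\big).$$

*Proof.* Let $E'$ be the $(j-1)$-st term of the filtration. Extensions of $W_j$ by $E'$ form the stack $\operatorname{Ext}^1(W_j,E')/\operatorname{Hom}(W_j,E')$. The groups $\operatorname{Ext}^k(W_j,E')$ vanish for $k\notin[0,3]$, so this stack has dimension at most $-\chi(W_j,E')+\operatorname{ext}^2(W_j,E')$. By Serre duality the last term is at most $\sum_{i<j}h_{ij}$. Forgetting the filtration is a representable morphism, hence passing to its image does not increase the dimension. ∎

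### 2.4. Slope semistable sheaves

Slope semistable sheaves are assumed to be torsion-free. They satisfy the Bogomolov inequality $\Delta\ge0$.

**Lemma 2.3.** *If $W,W'$ are $\mu$-semistable and $\mu(W)\ge\mu(W')$, then $\hom(W,W'\otimes K)\le C\,r(W)r(W')$. A family of $\mu$-semistable sheaves of class $w$ has dimension at most $\Delta(w)+Cr(w)^2$.*

*Proof.* The bundle $W^\vee\otimes W'^{\vee\vee}\otimes K$ is $\mu$-semistable [HL, Theorem 3.1.4], of ordinary slope at most $KH<\lambda$. Let $U$ be its subsheaf generated by global sections and let $Y\in|A|$ be general. Then $H^0(U(-Y))=0$ and $U|_Y$ is a globally generated bundle. Therefore
$$h^0(U)\le h^0(U|_Y)\le\operatorname{rk}U+\deg U|_Y\le(1+\lambda|KH|)\operatorname{rk}U.$$
The second statement follows from $\operatorname{ext}^1(W,W)-\hom(W,W)=-\chi(w,w)+\hom(W,W\otimes K)$. ∎

**Theorem 2.4** ([La, Theorem 3.1]). *Let $W$ be $\mu$-semistable and let $Y\in|A|$ be general. The HN slopes $\alpha_1,\dots,\alpha_{r(W)}$ of $W|_Y$, repeated according to the ranks, satisfy $\sum_{i<j}(\alpha_i-\alpha_j)^2\le \lambda^2\Delta(W)$.*

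If $\bar\alpha$ denotes the average of these slopes, then the Cauchy–Schwarz inequality gives
$$\sum_i|\alpha_i-\bar\alpha|\le \lambda\sqrt{\Delta(W)}.\tag{2.5}$$

Let $\mathfrak M^\mu(v)$ be the stack of $\mu$-semistable sheaves of class $v$. We call a sheaf $E$ *good* if it is $\mu$-stable and the traceless part $\operatorname{Ext}^2(E,E)_0$ vanishes. Good sheaves form a smooth open substack of the expected dimension
$$\operatorname{ed}(v)=-\chi(v,v)+p_g(X)=\Delta-r^2\chi(\mathcal O_X)+p_g(X).$$

**Theorem 2.5** ([Fo, GL, OG]). *Fix $r,c$ and $N\geq 1$. For $\Delta\gg0$, the stack of good sheaves is non-empty and irreducible, and its complement in $\mathfrak M^\mu(v)$ has dimension at most $\operatorname{ed}(v)-N$.*

*Proof.* For $\mu$-stable sheaves this is proved in the cited papers (see also [HL, Chapters 5 and 9]). Any other member of $\mathfrak M^\mu(v)$ is an extension of two $\mu$-semistable sheaves of the same slope. Their invariants satisfy
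$$\frac\Delta r=\frac{\Delta_1}{r_1}+\frac{\Delta_2}{r_2}+\frac{|r_2\xi_1-r_1\xi_2|^2}{rr_1r_2}.$$
Hence $\Delta_1+\Delta_2\le(1-\frac1r)\Delta$. By Lemmas 2.2 and 2.3, these extensions have dimension at most $(1-\frac1{2r})\Delta+C(\sqrt\Delta+1)$, where $C$ depends on $r$. ∎

## 3. Sheaves of dimension one

### 3.1. Fixed support

Let $T$ be a pure one-dimensional sheaf with Fitting support $D=\sum k_\Gamma\Gamma$. At the generic point of $\Gamma$ it is a direct sum of cyclic modules of lengths $b_i$. We put
$$n_j=\#\{i: b_i\ge j\},\qquad e_\Gamma(T)=\sum_{i,i'}\min(b_i,b_{i'})=\sum_j n_j^2.$$
We say that $T$ is *$h$-generated*, for $h\in\mathbb N\cup\{\infty\}$, if $n_1\le h$ for every $\Gamma$. In this case
$$\sum_\Gamma e_\Gamma(T)\,K\Gamma\ \le\ \kappa_h(D):=\sum_\Gamma k_\Gamma\min(h,k_\Gamma)\max(K\Gamma,0).$$
Note that $\kappa_\infty=\kappa$. Estimates of the following kind are due to Chaudouard–Laumon [CL] and Yuan [Yu]. We include a proof of the version that we need.

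**Lemma 3.1.** *An irreducible family of pure sheaves with fixed Fitting support $D$ and general member $T$ has dimension at most $\frac12\big(D^2+\sum_\Gamma e_\Gamma(T)K\Gamma\big)$.*

*Proof.* Let $\varphi:\widetilde X\to X$ be the blow-up of a point $x$, with exceptional curve $\Gamma_x$, and let $m_\Gamma=\operatorname{mult}_x\Gamma$. Locally, $T$ is the cokernel of an injective square matrix. Hence $L\varphi^*T$ is a pure sheaf with Fitting support $\varphi^*D$. As $L\varphi^*$ is fully faithful, it preserves the dimension of the family. The sum $\sum e_\Gamma K\Gamma$ changes by $\sum m_\Gamma e_\Gamma-e_{\Gamma_x}$.

This change is non-positive. Indeed, choose analytic coordinates at $x$ and restrict $T$ to a general line through $x$. The result is a module of finite length whose endomorphism algebra has dimension $e_{\Gamma_x}$. It deforms flatly to the restriction to a general nearby line, for which this dimension is $\sum m_\Gamma e_\Gamma$. The claim follows from upper semicontinuity. We can therefore assume that all components of $D$ are smooth.

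Filter $T$ by the maximal subsheaves supported on $\Gamma_1$, on $\Gamma_1\cup\Gamma_2$, and so on. Lemma 2.2 applies with $h_{ij}=0$. It reduces the statement to $D=k\Gamma$, where $\Gamma$ is smooth of genus $g$.

Let $V=\ker(T\to T(\Gamma))$ and $T'=T/V$. Then $V$ is a bundle of rank $n_1$ on $\Gamma$, and $T'$ is pure with invariants $n_2,n_3,\dots$. Let $U=\operatorname{Tor}_1(T',\mathcal O_\Gamma)$. Adjunction gives an exact sequence
$$0\to\operatorname{Ext}^1_\Gamma(T'|_\Gamma,V)\to\operatorname{Ext}^1_X(T',V)\to\operatorname{Hom}_\Gamma(U,V)\to0.$$
The class of $T$ is mapped to the connecting map $U\to V$, which is injective by the definition of $V$.

For fixed $T'$, the injections $U\to V$ with varying $V$ form a stack of dimension $-\chi_\Gamma(V/U,V)$. Hence the fibers of $T\mapsto T'$ have dimension at most
$$-\chi_\Gamma(V/U,V)-\chi_\Gamma(T'|_\Gamma,V)=-\chi_\Gamma(V,V)-\chi_X(T',V)=n_1^2(g-1)+n_1(k-n_1)\Gamma^2.$$
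We conclude by induction on $k$, using $2g-2=\Gamma^2+K\Gamma$. ∎

### 3.2. Moving support

**Lemma 3.2.** *Consider an irreducible family of $h$-generated pure one-dimensional sheaves. Let $D$ be the Fitting support of a general member, and let $M$ be the positive part of the Zariski decomposition of $D_{\rm red}$. Then the dimension of the family is at most*
$$\tfrac12\big(D^2+M^2+\kappa_h(D)\big)+C\,HD.$$

*Proof.* By Lemma 3.1 it is enough to show that the supports depend on at most $\frac12M^2+C\,HD$ parameters. A divisor of a given degree is determined by its reduction up to finitely many choices. As $HD\ge\delta$, it suffices to prove $h^0(L)\le\frac12M^2+C\,HD$ for all divisors $L\equiv D_{\rm red}$.

Let $N=D_{\rm red}-M$, and fix an ample divisor $A_1$ such that $K+A_1$ is effective. Put $L'=L-\lfloor N\rfloor+A_1\equiv M+\{N\}+A_1$. By the Kawamata–Viehweg theorem for surfaces [Sa, Theorem 5.1],
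$$h^0(L)=h^0(L-\lfloor N\rfloor)\le h^0(K+L')=\chi(\mathcal O_X)+\tfrac12L'(L'+K).$$
Now we use $M\{N\}=0$, $\{N\}^2\le0$ and (2.1). ∎

### 3.3. The invariant $\theta$

The number $\theta=\theta(X,H)$ defined in (1.1) does not change when $H$ is rescaled. It is finite, as $\kappa(D)\le C(HD)^2$, while the denominator is at least $HD$ and $HD\le1$.

**Lemma 3.3.** *Let $D$ be an effective $\mathbb R$-divisor and let $y>0$. If $yH-D$ is pseudo-effective, then $\kappa(D)\le\theta\big(y^2-(yH-D)^2\big)$.*

*Proof.* Let $yH-D\equiv P+N$ be the Zariski decomposition. Then $\kappa(D)\le\kappa(D+N)\le\theta(y^2-P^2)$ and $P^2\ge(yH-D)^2$. ∎

**Example 3.4.** If $-K$ is nef, then $\theta=0$.

Assume instead that the negative curves on $X$ are pairwise disjoint, and that $K\Gamma\le\theta_0|\Gamma^2|$ for some $\theta_0\ge0$ and all integral curves $\Gamma$. Write $D=D_-+D_+$, where $D_-$ collects the negative curves. If $H-D$ is nef, then
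$$H^2-(H-D)^2=(2HD_--D_-^2)+\big(2(H-D)D_++D_+^2\big)\ge\sum k_\Gamma^2|\Gamma^2|,$$
hence $\theta\le\theta_0$. This gives $\theta<1$ on all Hirzebruch surfaces. It also gives $\theta\le1-2/\chi(\mathcal O_X)$ on Jacobian elliptic surfaces of Picard rank two over $\mathbb P^1$ with $\chi(\mathcal O_X)\ge2$.

**Example 3.5.** Let $X$ have Picard rank one and let $\Gamma_0$ be a curve of minimal degree. Put $\theta_0=\max(K\Gamma_0,0)/\Gamma_0^2$. Then
$$\kappa(D)\le\theta_0(HD)^2\tag{3.1}$$
for all effective $D$, with equality for multiples of $\Gamma_0$. It follows that $\theta=\theta_0$.

## 4. Families of semistable objects

### 4.1. The canonical filtration

Let $E$ be a balanced object of an arbitrary class $w$. Let $T_0\subset T_1\subset H^0(E)$ be the maximal subsheaves of dimension $\le0$ and $\le1$, and let $T=T_1/T_0$. Then $E$ has a filtration in $\mathcal A$ with successive factors
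$$F_1[1],\ F_2[1],\ \dots,\ T_0,\ T,\ G_1,\ G_2,\ \dots\tag{4.1}$$
Here $F_i$ and $G_i$ are the $\mu$-semistable HN factors of $H^{-1}(E)$ and of $H^0(E)/T_1$, ordered by decreasing slopes. We call the factors $F_i[1]$ *negative* and the factors $G_i$ *positive*.

We write $r_i,\xi_i,d_i,\Delta_i$ for the invariants of the factors of (4.1), and $\pi_{ij}$ for the value of $\pi$ on a pair of them. The symbol $\sum^\pm$ denotes a sum over the factors of the given sign. Let $\ell$ be the length of $T_0$ and let $D$ be the Fitting support of $T$. We define
$$t=HD,\qquad r_\pm=\textstyle\sum^\pm|r_i|,\qquad R=r_++r_-,\qquad P_\pm=\sum^\pm\xi_i,\qquad p_\pm=HP_\pm,$$
$$a_+=\rho^2r_+^2+\textstyle\sum^+\Delta_i,\qquad a_-=\rho^2r_-^2+\sum^-\Delta_i+2\ell.$$
Then $r(E)=r_+-r_-$ and $\xi(E)=P_++P_-+D$.

### 4.2. Bogomolov-type inequalities

**Lemma 4.1.** *Every factor of (4.1) satisfies $d_i\ge\rho|r_i|$. For each sign we have*
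$$a_\pm+\Big(\sum\nolimits^\pm|\xi_i^\perp|\Big)^2\le p_\pm^2,\qquad a_\pm+\sum\nolimits^\pm_{i<j}\pi_{ij}\le p_\pm^2,\qquad \rho^2r_\pm^2+\Big(\sum\nolimits^\pm\sqrt{\Delta_i}\Big)^2\le p_\pm^2.$$
*In particular, $P_\pm^2\ge a_\pm\ge0$.*

*Proof.* Fix a sign. If there are no negative factors, then $T_0$ is a subobject of $E$ with $\nu(T_0)=\ell$, hence $\ell=0$. We can therefore assume that there are factors of the given sign.

For the positive sign let $W_1,\dots,W_q$ be the sheaves $G_i$, and put $\ell'=0$. For the negative sign let them be the sheaves $F_i$ in the reverse order, and put $\ell'=\ell$. In this proof we write $r_j=\operatorname{rk}W_j$, $\mu_j=|\mu(W_j)|$, $\nu_j=\nu(W_j)$ and $p=p_\pm$. Then $\mu_1\ge\dots\ge\mu_q$ and
$$\Delta_j+|\xi_j^\perp|^2=r_j^2(\mu_j^2-\rho^2)-2r_j\nu_j.\tag{4.2}$$
Semistability of $E$, applied to the terms of (4.1), gives
$$\sum_{j\ge k}\nu_j\ge0\quad\text{for all }k,\qquad\sum_j\nu_j\ge\ell'.$$
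In particular $\nu_q\ge0$. Now (4.2) and the Bogomolov inequality imply $\mu_q\ge\rho$, which proves the first statement.

Let $m_1\le\dots\le m_q$ be real numbers with $m_j\ge r_j$. Summation by parts gives $\sum m_j\nu_j\ge m_1\ell'\ge\ell'$. By (4.2),
$$\sum_j\frac{m_j}{r_j}\big(\Delta_j+|\xi_j^\perp|^2\big)+2\ell'\le\sum_jm_jr_j(\mu_j^2-\rho^2).\tag{4.3}$$

First take $m_j=p/\mu_j$. By the Cauchy–Schwarz inequality, the right hand side is
$$p^2-\rho^2p\sum r_j/\mu_j\le p^2-\rho^2r_\pm^2.$$
As $\sum r_j/m_j=1$, we also have $\sum\frac{m_j}{r_j}y_j^2\ge(\sum y_j)^2$ for all real $y_j$. This proves the first and the third inequalities.

Next take $m_j=r_1+\dots+r_j$. The right hand side of (4.3) is at most
$$\sum_{i\le j}r_ir_j(\mu_i\mu_j-\rho^2)=p^2-\rho^2r_\pm^2-\sum_{i<j}\pi_{ij}.$$
This proves the second inequality. ∎

We define the *defect* of $E$ to be
$$\gamma=\bar\Delta(w)-\textstyle\sum^+\Delta_i-\sum^-\Delta_i-2\ell-t^2.$$
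As $\nu(w)=0$ and $d=d(w)=p_++p_-+t$, we have
$$\begin{aligned}\gamma&=d^2-a_+-a_--t^2+2\rho^2r_+r_-\\&=(p_+^2-a_+)+(p_-^2-a_-)+2(p_+p_-+\rho^2r_+r_-)+2t(p_++p_-).\end{aligned}\tag{4.4}$$
By Lemma 4.1 all four summands are non-negative, and we obtain the following.

**Corollary 4.2.** *We have*
$$\sum_{i<j}\pi_{ij}\le\gamma,\qquad\sum\nolimits^\pm|\xi_i^\perp|\le\sqrt\gamma,\qquad\rho Rt\le\gamma,\qquad R^2\le r(E)^2+\gamma/\rho^2,$$
*where the first sum runs over all pairs of factors of (4.1).*

### 4.3. The dimension estimate

**Theorem 4.3.** *Let $\mathfrak Z$ be an irreducible family of balanced objects of class $w$ whose sheaves $T$ are $h$-generated. Consider the invariants of a general member and put $\tau=M^2+\kappa_h(D)$, where $M$ is the positive part of $D_{\rm red}$. Then*
$$\dim\mathfrak Z\le\tfrac12\big(\Delta(w)+\bar\Delta(w)-\gamma-t^2+\tau\big)+C\big(\gamma/\rho+R\sqrt\gamma+R^2+t\big).$$

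*Proof.* We apply Lemma 2.2 to (4.1). For $i<j$ we can take $h_{ij}=0$, unless both factors are positive or both are negative. In these cases we can take $h_{ij}=C|r_ir_j|$ by Lemma 2.3.

The factors of nonzero rank contribute at most $\Delta_i+Cr_i^2$ each. The stack of sheaves of length $\ell$ has dimension $\ell$ [HL, Theorem 6.A.1]. The factor $T$ contributes at most $\frac12(D^2+\tau)+Ct$ by Lemma 3.2.

Let $\Sigma=\sum^+\Delta_i+\sum^-\Delta_i$. Then $\sum_{i<j}\langle w_i,w_j\rangle=\frac12(\Delta(w)-\Sigma-D^2)$, and (2.2) gives
$$\dim\mathfrak Z\le\tfrac12\big(\Delta(w)+\Sigma+2\ell+\tau\big)+\tfrac12\sum_{i<j}\big|K(r_j\xi_i-r_i\xi_j)\big|+C(R^2+t).$$
We have $\Sigma+2\ell=\bar\Delta(w)-\gamma-t^2$. By (2.1), (2.3) and Corollary 4.2, the middle term is at most
$$C\sum_{i<j}|r_jd_i-r_id_j|+CR\sum_i|\xi_i^\perp|\le C\big(\gamma/\rho+R\sqrt\gamma\big).\qquad∎$$

## 5. Sheaves destabilized by wall-crossing

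From now on the constants $C,\rho_0,\varepsilon$ may also depend on $r,c,B$. They never depend on $\Delta$.

### 5.1. Twisted morphisms

For a balanced object $W$ we put $u_W=d_W-\rho r_W$ and $z_W=\sqrt{u_Wd_W}$. By Lemma 4.1,
$$u_W=(p_+-\rho r_+)+t+p_-+\rho r_-\le2d_W,\qquad\rho R_W\le d_W.\tag{5.1}$$
Therefore each of the numbers
$$u_W,\qquad t,\qquad p_-,\qquad\sqrt{p_+^2-\rho^2r_+^2},\qquad|\xi_W^\perp|\tag{5.2}$$
is at most $Cz_W$. For the last one we use $|P_\pm^\perp|^2\le p_\pm^2-\rho^2r_\pm^2$ and (2.1).

**Lemma 5.1.** *Let $S,Q$ be balanced, and assume that $S$ is a torsion-free sheaf. Then*
$$\hom(S,Q\otimes K)-\chi(Q,S)\le\langle S,Q\rangle+C\,(R_Qz_S+r_Sz_Q+r_SR_Q).$$

*Proof.* We have $r_Q\xi_S-r_S\xi_Q=r_Q(u_SH+\xi_S^\perp)-r_S(u_QH+\xi_Q^\perp)$. By (2.2) and (5.2), the difference $-\chi(Q,S)-\langle S,Q\rangle$ is bounded by the stated error term. It remains to bound $\hom(S,Q\otimes K)$ in the same way.

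Let $Y\in|A|$ be general. As $A-K$ is ample, Theorem 2.1 gives $\operatorname{Hom}(S,Q\otimes K(-Y))=0$. Hence
$$\hom(S,Q\otimes K)\le\hom_Y(S|_Y,(Q\otimes K)|_Y),$$
where the restrictions are derived. For $W=S,Q$, the factors of (4.1) restrict to shifts of vector bundles and to a torsion sheaf of length $\lambda t$.

Let $\alpha_i(W)$, for $1\le i\le R_W$, be the HN slopes of all these bundles, repeated according to the ranks. Put $\alpha=\lambda(\rho+\beta H)$. By (2.5), Lemma 4.1 and (5.2),
$$\sum_i|\alpha_i(W)-\alpha|\le\lambda(p_+-\rho r_+)+\lambda(p_-+\rho r_-)+\lambda\sum_\pm\sqrt{p_\pm^2-\rho^2r_\pm^2}\le Cz_W.$$
A semistable bundle $U$ on $Y$ satisfies $h^0(U)+h^1(U)\le|\deg U|+C\operatorname{rk}U$, and tensor products of semistable bundles are semistable. Therefore
$$\hom_Y(S|_Y,(Q\otimes K)|_Y)\le\sum_{i,j}\big(|\alpha_i(S)-\alpha_j(Q)|+C\big)+\lambda r_St_Q,$$
and the required bound follows. ∎

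### 5.2. The unstable locus

**Theorem 5.2.** *Let $(X,H)$ be arbitrary. There exists $\rho_0$ such that, for all $\Delta$ and all $\rho\ge\rho_0$, the $\mu$-stable sheaves of class $v$ that are not $\sigma_\rho$-stable form a family of dimension at most $\Delta-\delta\rho/2$.*

*Proof.* Such a sheaf $E$ is strictly semistable for some $\sigma_{\rho'}$ with $\rho'\ge\rho$. There is then an exact sequence $0\to S\to E\to Q\to0$ of objects balanced for $\sigma_{\rho'}$. It induces an exact sequence of sheaves
$$0\to H^{-1}(Q)\to S\to E\to H^0(Q)\to0.\tag{5.3}$$
Hence $S$ is a torsion-free sheaf, and the factor $T$ of $Q$ is $r$-generated.

As $E$ is $\mu$-stable and $0<d_S<d_E$, this sequence also shows that $\mu(S)<\mu(E)$. Therefore $r_Sd_Q-r_Qd_S\ge\delta$. It follows that the class of $S$ determines $\rho'$, so there are countably many possibilities for these data. We can fix one of them and rename $\rho'$ as $\rho$.

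Let $\pi=\pi(S,Q)$. By (2.3) we have $\pi\ge\delta\rho$. The identity $\pi=u_Sd_Q+\rho r_Su_Q$, together with (5.1) and $r_S+r_Q=r$, gives
$$u_Sd_Q\le\pi,\qquad\rho r_Su_Q\le\pi,\qquad d_Su_Q\le2\pi,\qquad d_Sd_Q\le\pi+\rho^2r^2.$$
Let $\eta=\pi/\rho+\sqrt\pi+1$. Then
$$R_Qz_S+r_Sz_Q+r_SR_Q\le\big(\sqrt{u_Sd_Q}+\sqrt{d_Su_Q}\big)\frac{\sqrt{d_Sd_Q}}\rho+\frac{d_Sd_Q}{\rho^2}\le C\eta.\tag{5.4}$$

Let $f=\operatorname{rk}H^{-1}(Q)$. By (5.3) we have $f\le r_S\le r+f$ and $R_Q\le r+f$. By (5.1) we have $t_Q\le u_Q\le\pi/\rho$ and $f^2\le r_Su_Q/\rho\le\pi/\rho^2$. Therefore
$$r_S^2+R_Q^2+t_Q\le C\eta.\tag{5.5}$$

Now apply Theorem 4.3 to the families of objects $W=S$ and $W=Q$ that occur. In both cases $\tau\le t^2+Ct$, as $M^2\le t^2$ and $\kappa_r(D)\le Ct$. For large $\rho$ we have $-\gamma/2+C(\gamma/\rho+R\sqrt\gamma)\le C'R^2$. By (5.5), these families have dimension at most $\frac12(\Delta(W)+\bar\Delta(W))+C\eta$.

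Finally, we have
$$\Delta(v)=\Delta(S)+\Delta(Q)+2\langle S,Q\rangle,\qquad\bar\Delta(v)=\bar\Delta(S)+\bar\Delta(Q)+2\pi.$$
By Lemma 2.2, Lemma 5.1 and (5.4), the sheaves $E$ have dimension at most
$$\tfrac12\big(\Delta(v)+\bar\Delta(v)\big)-\pi+C\eta\le\Delta-\pi+C'\eta.$$
As $\pi\ge\delta\rho$, this is at most $\Delta-\pi/2$ when $\rho_0$ is large. ∎

Together with Theorem 2.5 this gives the following.

**Corollary 5.3.** *There exist $\rho_0,\Delta_0$ such that a general good sheaf is $\sigma_\rho$-stable for all $\rho\ge\rho_0$ and $\Delta\ge\Delta_0$. In particular, $\mathfrak M_\rho(v)$ has a component of dimension $\operatorname{ed}(v)$ birational to $\mathfrak M^\mu(v)$.*

## 6. Irreducibility

In this section we assume that either $\theta<1$, or $X$ has Picard rank one and $\theta\le1$.

**Theorem 6.1.** *There exist $\rho_0$ and $\varepsilon>0$ such that, for all $\Delta$ and all $\rho\ge\rho_0$, the objects of $\mathfrak M_\rho(v)$ that are not $\mu$-semistable sheaves form a family of dimension at most $\Delta-\varepsilon\rho$.*

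*Proof.* Let $\mathfrak Z$ be an irreducible component of this family and let $E$ be its general member. As $r\ge1$, there is a positive factor in (4.1). By assumption there is also another positive factor, a negative factor, or a nonzero factor $T$. (Recall that $T_0\ne0$ forces the existence of a negative factor.) By (2.3) and Corollary 4.2, we obtain $\gamma\ge\delta\rho$.

Corollary 4.2 also gives $t\le\gamma/\rho$ and $R\le r+\sqrt\gamma/\rho$. Hence Theorem 4.3, applied with $h=\infty$, becomes
$$\dim\mathfrak Z\le\Delta+\tfrac12(\tau-t^2-\gamma)+C(\gamma/\rho+\sqrt\gamma+1).\tag{6.1}$$
It is therefore enough to find a constant $\varepsilon_0>0$ such that
$$\tau-t^2-\gamma\le-\varepsilon_0\gamma+Ct.\tag{6.2}$$

The divisor $D'=D-M$ is effective and $D'\ge D-D_{\rm red}$. As $k^2-(k-1)^2\le2k$, we have
$$\tau=M^2+\kappa(D)\le M^2+\kappa(D')+Ct.\tag{6.3}$$
If $X$ has Picard rank one and $\theta\le1$, then (3.1) gives $\tau\le(HM)^2+(HD')^2+Ct\le t^2+Ct$. This proves (6.2) with $\varepsilon_0=1$.

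Assume now that $\theta<1$. Write $\xi=\xi(v)=dH+\xi_0$ and
$$P=\xi-D'=P_++P_-+M.$$
By Lemma 4.1, the three summands lie in the closed positive cone, and $P^2\ge a_++a_-+M^2$.

Choose $C_0\geq0$ such that $C_0H-\xi_0$ is nef, and let $y=d+C_0$. Then $yH-D'=P+(C_0H-\xi_0)$ is pseudo-effective, and
$$y^2-(yH-D')^2=\xi^2-P^2+2(C_0H-\xi_0)D'\le d^2-P^2+Ct.$$
By Lemma 3.3 and (4.4),
$$\kappa(D')\le\theta\,(d^2-a_+-a_--M^2)+Ct\le\theta\,(\gamma+t^2-M^2)+Ct.$$
Substituting this into (6.3), we obtain
$$\tau-t^2-\gamma\le-(1-\theta)(\gamma+t^2-M^2)+Ct.$$
As $M^2\le t^2$, this proves (6.2) with $\varepsilon_0=1-\theta$. ∎

**Theorem 6.2.** *Fix $r,c,B$ and $N\ge4$. There exist $\rho_0,\Delta_0$ such that the following holds for all $\rho\ge\rho_0$ and $\Delta\ge\Delta_0$.*

1. *The stack $\mathfrak M_\rho(v)$ is non-empty and irreducible. It is a normal, locally factorial local complete intersection of dimension $\operatorname{ed}(v)$.*
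2. *The stack $\mathfrak M_\rho(v)$ and the stack of Gieseker semistable sheaves of class $v$ have a common smooth open substack, whose complement has codimension at least $N$ in both.*

*Proof.* Let $\mathfrak U$ be the stack of good sheaves that are $\sigma_\rho$-stable. By Theorems 2.5, 5.2 and 6.1, we can choose $\rho_0,\Delta_0$ such that $\mathfrak U$ is non-empty, smooth and irreducible of dimension $\operatorname{ed}(v)$, and its complements in $\mathfrak M^\mu(v)$ and in $\mathfrak M_\rho(v)$ have dimension at most $\operatorname{ed}(v)-N$. The Gieseker stack lies between $\mathfrak U$ and $\mathfrak M^\mu(v)$.

Let $E\in\mathfrak M_\rho(v)$. By Serre duality and Lemma 4.1,
$$\operatorname{Ext}^3(E,E)^\vee=\operatorname{Hom}(H^0(E),H^{-1}(E)\otimes K)=0\qquad\text{if }2\rho>KH.$$
The trace of an obstruction to deforming $E$ is the obstruction to deforming $\det E$, and the latter vanishes (see [HT]). Hence a versal deformation space of $E$ is cut out in $\operatorname{Ext}^1(E,E)$ by $\operatorname{ext}^2(E,E)-p_g(X)$ equations.

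It follows that every component of $\mathfrak M_\rho(v)$ has dimension at least $\operatorname{ed}(v)$. Therefore $\mathfrak U$ is dense, and the stack is an irreducible local complete intersection. It is smooth outside of codimension $4$. It is thus normal by Serre's criterion, and locally factorial by [Gr, XI, 3.14]. ∎

## 7. Components of excess dimension

### 7.1. Construction

The argument of the next lemma is standard in the study of restrictions to curves (cf. [FL]).

**Lemma 7.1.** *Let $\Gamma\subset X$ be an integral curve and let $\rho>H\Gamma$. A semistable vector bundle $T$ on $\Gamma$ with $\nu(T)=0$ is balanced. If $T$ is a line bundle, then it is a stable object.*

*Proof.* Let $S\subset T$ be a subobject in $\mathcal A$ all of whose quotients have $\nu\ge0$. It is enough to show that $S$ is a subsheaf of $T$. The object $S$ is a sheaf, and $F=\ker(S\to T)$ is torsion-free with slopes $\mu\le0$.

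Assume that $F\ne0$. As in Lemma 4.1, the torsion-free quotient of $S$ has slopes $\mu\ge\rho$. The natural map $S(-\Gamma)\to S$ factors through a nonzero map $S(-\Gamma)\to F$. This implies $\rho\le H\Gamma$, which is a contradiction. ∎

**Theorem 7.2.** *Assume that $X$ is minimal and $\theta>1$, and let $B=K/2$. There exists $\varepsilon>0$ such that for every $\Delta\gg0$ there is $\rho\ge\varepsilon\sqrt\Delta$ for which $\mathfrak M_\rho(v)$ has a component of dimension $\operatorname{ed}(v)$ and a component of dimension at least $(1+\varepsilon)\Delta$.*

*If $X$ contains no smooth rational curve, then $\rho$ can be chosen such that the general members of both components are stable.*

*Proof.* The first component exists by Corollary 5.3. By assumption there is an effective $\mathbb R$-divisor $D$ such that $H-D$ is nef and
$$\Theta:=\kappa(D)+(H-D)^2>1.$$
As $X$ is minimal, every integral curve with $K\Gamma<0$ is nef. Removing such curves from $D$ keeps $H-D$ nef and does not decrease $\Theta$.

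After a small perturbation of $D$, and after replacing $A$ by a multiple, we can assume that $\lambda D=\sum_{i=1}^lk_i\Gamma_i$ has integer coefficients and that $L=A-\lambda D$ is very ample. Then
$$\sum k_i^2K\Gamma_i+L^2=\Theta\lambda^2.$$

Fix a small $\eta>0$. For $\Delta\gg0$ we choose $s\in\lambda\mathbb Z$ such that the radius determined by (2.4) satisfies $r\rho=\eta\sqrt\Delta+O(1)$. A one-dimensional sheaf $T$ has $\nu(T)=\chi(T)+sHc_1(T)$, and $sH$ is an integral class. Hence every integral curve carries line bundles with $\nu=0$.

We choose $m\in r\mathbb Z$ with $m\lambda=d(v)-2r\rho+O(1)$. Let $v'$ be obtained from $v$ by subtracting the class of a one-dimensional sheaf with $c_1=mA$ and $\nu=0$. Then $\nu(v')=0$ and $\Delta(v')=3r^2\rho^2+O(\rho)$. By Corollary 5.3, applied to $v'\otimes\mathcal O(mA/r)$, there is a torsion-free sheaf $V$ of class $v'$ that is balanced and stable.

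For $1\le i\le l$, let $T_i^\circ$ be a direct sum of $mk_i$ line bundles on $\Gamma_i$ with $\nu=0$. Let $\mathfrak B_i$ be the component containing $T_i^\circ$ of the smooth stack of semistable bundles on $\Gamma_i$. Its dimension is $\frac12m^2k_i^2(\Gamma_i^2+K\Gamma_i)$, and its members are balanced by Lemma 7.1.

Let $T_{l+1}^\circ$ be a direct sum of line bundles with $\nu=0$ on $m$ general curves of $|L|$. It is also balanced. Consider the open stack of balanced pure sheaves whose support contains no $\Gamma_i$, and let $\mathfrak B_{l+1}$ be an irreducible component of it containing $T_{l+1}^\circ$. By deformation theory, $\dim\mathfrak B_{l+1}\ge m^2L^2$.

Let $\mathfrak E$ be the stack of filtered sheaves $E$ with successive factors $T_1,\dots,T_{l+1},V$, where $T_i\in\mathfrak B_i$. The groups $\operatorname{Ext}^2$ from later to earlier factors vanish by Serre duality. Therefore $\mathfrak E$ is irreducible, and the estimate of Lemma 2.2 with $h_{ij}=0$ is an equality for it. Every $E$ is balanced, and it determines the filtration, which is defined by supports.

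By (2.2), every one-dimensional sheaf $T$ with $\nu(T)=0$ satisfies
$$-\chi(V,T)\ge(2r\rho-C)\,Hc_1(T)>0.\tag{7.1}$$
We conclude that
$$\dim\mathfrak M_\rho(v)\ge\dim\mathfrak E\ge\tfrac12m^2\Big(A^2+L^2+\sum k_i^2K\Gamma_i\Big)-1\ge\frac{1+\Theta}2(1-3\eta)^2\Delta\tag{7.2}$$
for $\Delta\gg0$. For small $\eta$ this proves the first statement.

Assume now that $X$ contains no smooth rational curve. Then all $\Gamma_i$ have positive arithmetic genus, and we can choose the summands $L_j$ of $\bigoplus T_i^\circ$ to be pairwise non-isomorphic. By (7.1) there is an extension $0\to\bigoplus L_j\to E^\circ\to V\to0$ all of whose components are nonzero. As $V$ and the $L_j$ are distinct stable objects, we have $\operatorname{Hom}(E^\circ,L_j)=0$ for all $j$.

Hence every proper balanced subobject of $E^\circ$ has only sheaves $L_j$ as its stable factors. Decreasing $\rho$ decreases $s$ and makes all $\nu(L_j)$ negative. Therefore $E^\circ$ is $\sigma_{\rho'}$-stable for $\rho'$ slightly smaller than $\rho$. By openness, the same holds for a general member of $\mathfrak E$. ∎

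### 7.2. Surfaces of Picard rank one

**Theorem 7.3.** *Let $X$ have Picard rank one and let $\Gamma_0$ be a curve of minimal degree. Fix $r\geq1$ and $c$, and let $\rho_0$ be sufficiently large.*

1. *If $H\Gamma_0\ge HK$, then $\mathfrak M_\rho(v)$ is irreducible and normal of dimension $\operatorname{ed}(v)$ for all $\rho\ge\rho_0$ and $\Delta\gg0$.*
2. *If $H\Gamma_0<HK$, then for every $\Delta\gg0$ there is $\rho\ge\rho_0$ such that the stable locus of $\mathfrak M_\rho(v)$ is reducible. Moreover,*
$$\lim_{\Delta\to\infty}\ \frac1\Delta\,\max_{\rho\ge\rho_0}\dim\mathfrak M_\rho(v)=\frac{1+\theta}2=\frac{p_a(\Gamma_0)-1}{\Gamma_0^2}.$$

*Proof.* The stability conditions $\sigma_\rho$ do not depend on $B$, so we can take $B=K/2$. By Example 3.5, the first case means $\theta\le1$ and follows from Theorem 6.2.

In the second case $K$ is ample. Hence $X$ is minimal and contains no smooth rational curve, and Theorem 7.2 applies. Starting its proof with $D=\Gamma_0/H\Gamma_0$, we obtain $\Theta$ arbitrarily close to $\theta$. Then (7.2) gives the required lower bound for the limit.

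For the upper bound, note that (6.1) and (6.3) hold for every irreducible family in $\mathfrak M_\rho(v)$, without any assumption on $\theta$. By (3.1) we have $\tau\le\theta t^2+Ct$. As $\gamma\ge0$, we also have $t^2\le\bar\Delta(v)=\Delta$. Using $t\le\gamma/\rho$, we conclude that $\dim\mathfrak M_\rho(v)\le\frac{1+\theta}2\Delta+C$ for $\rho\ge\rho_0$. ∎

**Example 7.4.** Let $X\subset\mathbb P^3$ be a very general surface of degree $e\ge4$. By the Noether–Lefschetz theorem, $\Gamma_0$ is a plane section and $\theta=e-4$. The ideal sheaf of $n$ points has $\Delta=2n$. For large $n$ and $\rho$, its Bridgeland moduli stacks are irreducible when $e=4,5$. When $e\ge6$, their maximal dimension is $(e-3)n+o(n)$.
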